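# The nonlinear quantum Boltzmann equation for an electron–boson gas at all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two bands of fermions on $\mathbb Z^d$ that absorb and emit the quanta of a Bose field through an on-site interaction of strength $\lambda$. The initial state is any translation invariant, gauge invariant quasifree state with smooth momentum distributions. For $d$ larger than an absolute constant we prove that, as $\lambda\to0$, the momentum distributions at time $\lambda^{-2}\tau$ converge to the solution of the nonlinear quantum Boltzmann equation, uniformly on every bounded interval of $\tau$. The data need not be small or close to equilibrium, and the Hamiltonian contains no noise and no momentum cutoff.

## 1 Introduction

We study the evolution generated by

$$H=\sum_{\alpha=1}^3\int\omega_\alpha(p)\,\hat a_\alpha^*(p)\hat a_\alpha(p)\,dp+\lambda V,\qquad V=\sum_{x\in\mathbb Z^d}\big(a_2^*a_1a_3+a_1^*a_2a_3^*\big)(x).\tag{1.1}$$

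Here $a_1,a_2$ are Fermi fields and $a_3$ is a Bose field. The hopping is between nearest neighbors:

$$\omega_\alpha(p)=\mu_\alpha+J_\alpha\sum_{j=1}^d(1-\cos p^{(j)}),\qquad |J_1|,|J_2|,|J_3|\text{ nonzero and distinct}.\tag{1.2}$$

An electron passes from band 1 to band 2 by absorbing a boson and returns by emitting one. This is a lattice version of the Lee model [18], which we consider at positive density.

For a single particle in a weak random potential, the dynamics at times $t\sim\lambda^{-2}$ is given by a linear Boltzmann equation [25, 13]. The same holds for one electron in a phonon bath [10]. Erdős, Salmhofer and Yau [12] went beyond this time scale for the Anderson model and obtained the heat equation; see [3] for longer times and [23] for a claimed proof of absolutely continuous spectrum. In these problems the medium is given. In (1.1) each species is the medium of the other two, so the kinetic equation is nonlinear.

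Deriving a nonlinear quantum Boltzmann equation is an old problem, usually posed for fermions with a pair interaction [16, 15]. In [11] it was reduced, formally, to the persistence of quasifreeness. Term by term convergence of the perturbation series is studied in [2, 19]. Equilibrium time correlations are treated in [20, 21], and collision terms are identified near a Fermi ball and near a condensate in [4, 5]. In classical physics, Deng and Hani derived the wave kinetic equation, first for short kinetic times [6] and then for long ones [7]. Deng, Hani and Ma obtained the long time result for hard spheres [8]. To our knowledge, the theorem below is the first derivation of a nonlinear quantum collision operator from unitary dynamics that holds far from equilibrium and for all kinetic times.

There are two difficulties. First, the remainder of a truncated Duhamel expansion has to be evaluated in the unknown state at time $t$. Unitarity controls it in [12], and stationarity does so in equilibrium, but neither suffices here. Second, a power series in the coupling can only be expected to describe short kinetic times.

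We handle the remainder by a crude stability estimate, which uses only the boundedness of the Fermi fields and loses a factor $e^{o(\lambda^{-2})}$. To absorb this loss we expand to order $N\sim\lambda^{-2}$. At this order every loop of a Feynman graph carries a factor $\lambda^2$. This can pay either for the number of ways to close the loop or for one time integration, but not for both. Our main estimate shows, with no logarithmic loss, that both are never needed. For long times we resum the propagators and continue analytically in the coupling.

The inputs from earlier work are: (i) the Keldysh rules and the skeleton expansion [17]; (ii) the Gowers norms [14]; (iii) the tree packing theorem [22] and the cactus of minimum cuts [9]; (iv) resummation by a conformal map, as used in [1, 24]. Sorting graphs by their distance from a ladder follows the idea of [12]. The new ingredients are the graph estimates of Section 6 and the stability argument of Section 8.

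## 2 Statement of the main result

### 2.1 Notations

The torus $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ has measure one, and $\langle x\rangle=\max(1,|x|)$. Let $\sigma_1=\sigma_2=-1$ and $\sigma_3=1$. For momentum distributions $W_\alpha$ we write $W^<_\alpha=W_\alpha$ and $W_\alpha^>=1+\sigma_\alpha W_\alpha$.

The initial state $\rho_0$ is the gauge invariant quasifree state with

$$\rho_0\big(a_\alpha^*(y)a_\beta(x)\big)=\delta_{\alpha\beta}\int e^{ip\cdot(x-y)}W_\alpha(0,p)\,dp .$$

We realize it as the vacuum $\Psi_0$ of the usual doubled Fock space. The free evolution is generated there by the second quantization $L_0$ of a bounded operator. Let $V_\Lambda$ be the restriction of $V$ to a finite box $\Lambda$. Since $V_\Lambda$ is linear in the Bose field, $L_0+\lambda V_\Lambda$ is essentially self-adjoint on the vectors with finitely many particles. Each $\phi\in\{a_\alpha,a_\alpha^*\}$ therefore has a Heisenberg evolution $\phi_\Lambda(x,t)$. On these vectors,

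$$\phi_\Lambda(x,t)=\phi^0(x,t)+\lambda\int_0^tds\sum_{y\in\Lambda}g_\phi(x-y,t-s)\,\phi'_\Lambda(y,s)\phi''_\Lambda(y,s).\tag{2.1}$$

Here $\phi^0$ is the free field, $g_\phi$ is $\pm i$ times the free propagator, and $\|g_\phi(\cdot,s)\|_{\ell^1}\le C\langle s\rangle^{d/2}$. For $\phi=a_1,a_2,a_3$ the product $\phi'\phi''$ is $a_2a_3^*$, $a_1a_3$, $a_1^*a_2$, respectively. In all six equations we order the factors so that **$\phi'$ is a Fermi field**.

In a quantity with index $\alpha$, the sign $\int$ denotes integration over $p_2=p_1+p_3$ with $p_\alpha=p$ fixed. Functions with index $\beta$ are evaluated at $p_\beta$. Put $\Omega=\omega_1+\omega_3-\omega_2$. For six functions $F=(F_\alpha^\lessgtr)$ define

$$S_1^\lessgtr(F)=2\pi\!\int\!\delta(\Omega)F_2^\lessgtr F_3^\gtrless,\quad S_2^\lessgtr(F)=2\pi\!\int\!\delta(\Omega)F_1^\lessgtr F_3^\lessgtr,\quad S_3^\lessgtr(F)=2\pi\!\int\!\delta(\Omega)F_2^\lessgtr F_1^\gtrless .$$

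The quantum Boltzmann equation is

$$\partial_\tau W_\alpha=S_\alpha^<(W)\,W_\alpha^>-S_\alpha^>(W)\,W_\alpha^< .\tag{2.2}$$

For example, $\partial_\tau W_2=2\pi\int\delta(\Omega)\big[W_1W_3(1-W_2)-(1-W_1)(1+W_3)W_2\big]$. We also need the complex damping rates

$$\gamma_1=\int_0^\infty\! ds\!\int\! e^{is\Omega}(W_2+W_3),\quad \gamma_2=\int_0^\infty\! ds\!\int\! e^{-is\Omega}(1-W_1+W_3),\quad\gamma_3=\int_0^\infty\! ds\!\int\! e^{is\Omega}(W_1-W_2).$$

In terms of these, (2.2) reads

$$\partial_\tau W_\alpha^\lessgtr=-2(\operatorname{Re}\gamma_\alpha)W_\alpha^\lessgtr+S_\alpha^\lessgtr(W).\tag{2.3}$$

### 2.2 Main theorem

**Theorem 2.1.** *There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$, assume (1.2), and let $W_\alpha(0)$ be smooth with $W_\alpha^\lessgtr(0)\ge0$. Then (2.2) has a unique global continuous solution. For every $T<\infty$ and every $\alpha$,*

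$$\lim_{\lambda\to0}\ \sup\ \limsup_{\Lambda\uparrow\mathbb Z^d}\Big|\rho_0\big(a^*_{\alpha,\Lambda}(y,s)a_{\alpha,\Lambda}(x,t)\big)-\int e^{ip\cdot(x-y)-i(t-s)\omega_\alpha(p)}e^{-\int_{\lambda^2s}^{\lambda^2t}\gamma_\alpha(\tau,p)d\tau}\,W_\alpha(\lambda^2s,p)\,dp\Big|=0,\tag{2.4}$$

*where the supremum is over $x,y\in\mathbb Z^d$ and $0\le s\le t\le\lambda^{-2}T$. Moreover, every multi-time correlation function of the Fermi fields is given by Wick's rule, up to an error that tends to zero in the same sense.*

*Remarks.* (i) For $s=t$, (2.4) says that the three momentum distributions converge weakly to the solution of (2.2).

(ii) Our $d_0$ is extremely large. It comes from small exponents in the oscillatory estimates. We do not reach $d=3$, and we treat only homogeneous states.

(iii) Exchanging $a_1$ and $a_1^*$ gives the same theorem for the model in which two fermions combine into a bosonic molecule.

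(iv) The proof does not cover the pair interaction of [11]. That interaction has $n!$ graphs of order $n$ instead of $(n/2)!$, so our counting would not allow an expansion to order $\lambda^{-2}$.

From now on $T$ is fixed, $t_*=\lambda^{-2}T$, and $\lambda$ is small. Constants $C,c>0$ may depend on $d$, $T$, the dispersion relations and the initial data. They never depend on $\lambda$ or on a graph.

## 3 Preparations

### 3.1 Renormalized propagators

Let $r$ be a large absolute integer, to be fixed in Section 6.4, and set $d_0=100r$. A renormalized propagator will be a free phase multiplied by a function of finite norm

$$\|m\|=\|m\|_\infty+\sup_{\xi\ge1}\xi^r\|m_{>\xi}\|_2 .$$

Here $m_{>\xi}$ is the part of the Fourier series of $m$ with frequencies $|x|>\xi$. Clearly $\|m\|\le C\|m\|_{C^r}$. Let $P_\xi$ be a smooth frequency cutoff, equal to one for $|x|\le\xi/2$ and to zero for $|x|>\xi$. It is a convolution with a kernel of bounded $L^1$ norm, and $\|m-P_\xi m\|_2\le C\xi^{-r}\|m\|$.

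The Gowers norm on a compact abelian group is defined by

$$\|f\|_{U^k}^{2^k}=\int\Delta_{h_1}\cdots\Delta_{h_k}f(p)\,dp\,dh,\qquad \Delta_hf(p)=f(p+h)\overline{f(p)}.$$

For $k\ge2$ it is a norm. It is invariant under translations and under multiplication by characters, and it is multiplicative on tensor products. If each $b_i(h_1,\dots,h_k)$ is independent of $h_i$, then $k$ applications of the Schwarz inequality give

$$\Big|\int f(h_1+\dots+h_k)\prod_ib_i\,dh\Big|\le\|f\|_{U^k}\prod_i\|b_i\|_\infty.\tag{3.1}$$

**Lemma 3.1.** *Let $\omega$ be one of the $\omega_\alpha$.*

*(a) $\|m_1\cdots m_n\|\le C^n\sum_i\|m_i\|\prod_{j\ne i}\|m_j\|_\infty$.*

*(b) For $\xi\ge C\langle\theta\rangle$ we have $\|(e^{i\theta\omega}m)_{>\xi}\|_2\le\|m_{>\xi/2}\|_2+C\xi^{-r}\|m\|_2$. In particular, $\|e^{i\theta\omega}m\|\le C\langle\theta\rangle^r\|m\|$.*

*(c) Let $\Phi=\sum_j\varrho_j\cos(p^{(j)}-c_j)$ with all $\varrho_j\ge c|\theta|$. Uniformly in $x\in\mathbb Z^d$,*

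$$\Big|\int e^{i\Phi+ip\cdot x}P_{\langle\theta\rangle^{3/5}}m\Big|\le C\langle\theta\rangle^{-d/30}\|m\|,\qquad\Big|\int e^{i\Phi+ip\cdot x}m\Big|\le C\langle\theta\rangle^{-3r/5}\|m\|.$$

*(d) $\|e^{i\theta\omega}m\|_{U^{18}}\le C\langle\theta\rangle^{-c_0r}\|m\|$, where $c_0=2^{-37}$.*

### 3.2 The kinetic equation with two couplings

The analytic continuation will compare evolutions with couplings $\lambda z_1$ and $\lambda z_2$. For $z_1,z_2\in[0,1]$ put $\gamma^{(j)}(\tau)=z_j^2\gamma(z_j^2\tau)$. Omitting the index $\alpha$, consider

$$\begin{aligned}\partial_\tau F^>&=-\big(\gamma^{(1)}+\overline{\gamma^{(2)}}\big)F^>+z_1z_2S^>(F),\\ \partial_\tau F^<&=-\big(\gamma^{(2)}+\overline{\gamma^{(1)}}\big)F^<+z_1z_2S^<(F),\end{aligned}\qquad F^\lessgtr(0)=W^\lessgtr(0).\tag{3.2}$$

**Lemma 3.2.** *Equations (2.2) and (3.2) have unique global continuous solutions. On $[0,T]$ the functions $W,\gamma,F$ are bounded and Lipschitz with values in $C^r(\mathbb T^d)$, uniformly in $z_1,z_2$. If $z_1=z_2=1$, then $F^\lessgtr=W^\lessgtr$.*

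Both lemmas are proved in the Appendix.

## 4 The proof of the Main Theorem 2.1

A *letter* is a symbol $\phi(x,t)$ with $0\le t\le t_*$. A *word* $w$ is a finite sequence of letters, with length $|w|$ and adjoint $w^*$. If $m_j$ of its letters have their time in $[j,j+1)$, we set $w!=\prod_jm_j!$.

Iterating (2.1) with $\Lambda=\mathbb Z^d$ and coupling $\lambda z$ turns every letter, and hence every word, into a formal power series $w(z)$. Its $n$-th coefficient is a polynomial of degree $|w|+n$ in the free fields, with a summable kernel. Set

$$t_0=\varepsilon\lambda^{-2},\qquad N=\lfloor t_0/2\rfloor,\qquad\mathcal O=\{z\in\mathbb C:\operatorname{dist}(z,[0,1])<\eta\}.$$

The proof consists of three theorems. The first one continues the series from $z=0$ to $z=1$.

**Theorem 4.1 (Analytic continuation).** *There are $\varepsilon,\eta>0$ such that the following holds for small $\lambda$. For all words with $|w'w|\le2N$ there is an analytic function $f_{w',w}$ on $\mathcal O^2$ whose Taylor series at the origin agrees with $\rho_0(w'(z_1)w(z_2))$ up to total degree $2N$, and*

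$$|f_{w',w}|\le C^{|w'w|}\sqrt{(w'w)!}\,.$$

By the Riemann mapping theorem there are $R>1$ and an analytic map $h:\{|\zeta|\le R\}\to\mathcal O$ with real Taylor coefficients, $h(0)=0$ and $h(1)=1$. Define

$$\psi_n(w)=\text{coefficient of $\zeta^n$ in }w(h(\zeta))\Psi_0,\qquad\Psi(w)=\sum_{n\le N}\psi_n(w).$$

For $n,|w|\le N$, the number $\|\psi_n(w)\|^2$ is the coefficient of $\zeta_1^n\zeta_2^n$ in $f_{w^*,w}(h(\zeta_1),h(\zeta_2))$. Cauchy's estimate gives

$$\|\psi_n(w)\|\le R^{-n}C^{|w|}\sqrt{w!}\,.\tag{4.1}$$

**Theorem 4.2 (Error terms).** *For words of any fixed length and small $\lambda$, uniformly in all positions and times,*

$$\limsup_{\Lambda\uparrow\mathbb Z^d}\big\|\phi_\Lambda(x,t)\Psi(w)-\Psi(\phi(x,t)w)\big\|\le e^{-c\lambda^{-2}}.$$

**Theorem 4.3 (Main term).** *For words of fixed length, $f_{w',w}(1,1)$ is given by Wick's rule in terms of its values on pairs of letters, up to $o(1)$. For $w'=a_\alpha^*(y,s)$ and $w=a_\alpha(x,t)$ with $s\le t$, it equals the integral in (2.4) up to $o(1)$. The errors are uniform in positions and times.*

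*Proof of Theorem 2.1.* Consider letters $\phi_1,\dots,\phi_m$, where $\phi_2,\dots,\phi_{m-1}$ are fermionic. Fermi fields have norm one. By Theorem 4.2 we may therefore replace $\phi_{2,\Lambda}\cdots\phi_{m,\Lambda}\Psi_0$ by $\Psi(\phi_2\cdots\phi_m)$, and $\phi_{1,\Lambda}^*\Psi_0$ by $\Psi(\phi_1^*)$. The scalar product of these two vectors is a partial sum, at $(1,1)$, of the Taylor series of $f_{\phi_1,\phi_2\cdots\phi_m}(h(\zeta_1),h(\zeta_2))$. It differs from $f_{\phi_1,\phi_2\cdots\phi_m}(1,1)$ by $O(R^{-N})$. Theorem 4.3 and Lemma 3.2 complete the proof. $\square$

## 5 Graphical representation

### 5.1 Feynman rules

We recall the Keldysh rules [17], which are identities of formal power series. Write the $j$-th letter of a product as $U_j^{-1}\,\mathrm T[\phi^0(x,t)U_j]$. Here $\mathrm T$ denotes time ordering, and $U_j$ is the interaction picture evolution up to time $t_*$ with coupling $\lambda z_j$. The factors $U_j$ and $U_j^{-1}$ are the branches $+$ and $-$ of the $j$-th *fold*. The letter may be placed on either branch.

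In each fold put $\phi^c=(\phi^++\phi^-)/2$ and $\phi^q=\phi^+-\phi^-$. The letters may be taken of type $c$. The vertex $-i\lambda z_j(V^+-V^-)$ consists of terms of types $qcc$, $cqc$, $ccq$ and $\frac14qqq$. Hence every vertex has a half-line of type $q$.

A line joining $a_\alpha$ at time $t$ to $a_\alpha^*$ at time $s$ carries the factor $e^{-i(t-s)\omega_\alpha(p)}G_0(t,s;p)$. Within one fold,

$$G_0^{cq}=\mathbf 1_{t>s},\qquad G_0^{qc}=-\mathbf 1_{t<s},\qquad G_0^{qq}=0,\qquad G_0^{cc}=\tfrac12+\sigma_\alpha W_\alpha(0).$$

Between different folds only $G_0^{cc}$ is nonzero. It equals $W_\alpha^>(0)$ if $a_\alpha$ is in the left fold, and $\sigma_\alpha W_\alpha^<(0)$ otherwise.

We call a propagator $G$ *causal* if $G^{qq}=0$, and if $G^{cq}$ and $G^{qc}$ vanish unless both ends lie in one fold and the $c$-end is later. For causal propagators, following the $q$ half-lines gives:

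**(C)** In a nonzero term, every vertex starts a path along which the time increases, which stays in one fold, and which leaves the graph through an external leg.

In particular, vacuum graphs vanish. The full propagator between two folds involves only vertices of these folds. Once the types and the legs are given, the folds of all vertices are determined.

Every vertex has one half-line of each species. For a vertex set $U$, the number of boundary lines of each species therefore has the parity of $|U|$. Consequently no set has exactly one boundary line, and the lines of a three-line boundary have distinct species. The lines of a two-line boundary have the same species. They also have the same direction through $U$, because $U$ then contains equally many absorption and emission vertices.

### 5.2 Skeletons

A *skeleton* $\Gamma$ is a connected graph with no proper subgraph attached by only two lines or legs. If it has two legs, we also require that it cannot be disconnected by cutting one line. Summing the two-leg insertions on each line gives the usual skeleton expansion:

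* A truncated correlation function of $\nu\ge3$ letters is the sum over skeletons with $\nu$ legs, with the full propagator $G$ on all lines and legs.
* The full propagator satisfies

$$G=\sum_{k\ge0}G_0(\Sigma[G]G_0)^k,\tag{5.1}$$

where $\Sigma[G]$ is the sum over two-leg skeletons with amputated legs. Products include time integrations and index sums.

A skeleton with $n$ vertices and $\nu$ legs has $g$ loops, where $n=\nu-2+2g$. We close it to a graph $\hat\Gamma$. If $\nu=2$, we join the legs into one line $\ell_0$ and call its two ends *outer vertices*. If $\nu\ge3$, we attach all legs to one new outer vertex. In both cases **$\hat\Gamma$ is 3-edge-connected**.

Fix all indices and times. Let $\theta_\ell$ be the time difference along a line or leg $\ell\neq\ell_0$; we call $|\theta_\ell|$ its *length*. This line carries a function

$$f_\ell(p)=e^{-i\theta_\ell\omega(p)}m_\ell(p),$$

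where $m_\ell$ is an entry of $G$. On a leg there is in addition a character, which records the position of the letter. The momenta form a *flow* on $\hat\Gamma$, meaning that momentum is conserved at every vertex. The amplitude $A$ is the average of $\prod_\ell f_\ell(p_\ell)$ over the compact group of flows.

For $\nu=2$ we condition on $p_{\ell_0}=p$ and call the result $A_0(p)$. The contribution to $\Sigma(u,v)$ is then $A=e^{i(u-v)\omega}A_0$, where $u,v$ are the times of the outer vertices.

## 6 Estimates on Feynman graphs

Throughout this section $\|m_\ell\|\le B$ for all lines and legs. Constants $C$ may depend on $B$ but not on $\varepsilon$. The constants in $O(\cdot)$ are absolute.

### 6.1 Chains

A *piece* is a set of non-outer vertices with exactly four boundary lines in $\hat\Gamma$. It is connected, because each of its components has at least three boundary lines. A *chain* is a sequence of disjoint pieces in which consecutive pieces are joined by exactly two lines. Such a pair of lines is a *link*. Ladders are the basic example. Let $\varsigma(\Gamma)$ be the largest number of links in a family of disjoint chains.

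**Lemma 6.1.** *The number of skeletons with $n$ vertices, $g$ loops, unlabelled legs and $\varsigma(\Gamma)=\varsigma$ is at most $C^n(g-\varsigma)!$.*

*Proof.* Choose a spanning tree of $\Gamma$ that contains a spanning tree of each piece and one line of each link. Draw it as a plane tree with all remaining half-lines attached. Mark the legs, the pieces, and the tree lines of the links together with their direction along the chain. Also mark the two halves of the second line of each link as forward and backward. There are at most $C^n$ such marked trees. A piece has at most one forward and one backward half-line, so the second lines of the links are determined. The other $2(g-\varsigma)$ half-lines can be paired in at most $2^g(g-\varsigma)!$ ways. $\square$

We will keep the momenta in a set $D_0$ of at most three lines fixed. For $\nu\ge3$ we take $D_0=\emptyset$. For $\nu=2$ we take either $\{\ell_0\}$, or $\{\ell_0,\ell_1\}$ together with the bridge of $\hat\Gamma-\ell_0-\ell_1$, if there is one. There cannot be two bridges: they would give a partition of $\hat\Gamma$ into three parts with at most four crossing lines.

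A set of lines $D\supset D_0$ is *admissible* if every component of $\hat\Gamma-D_0$ has the following two properties:

* each partition into two parts is crossed by at least two lines outside $D$;
* each partition into seven parts is crossed by at least eight lines outside $D$.

The set $D_0$ is admissible. Indeed, seven parts with seven crossing lines would form a cycle, and then each part would contain an end of a line of $D_0$. A line $\ell\notin D$ is *critical* for $D$ if $D\cup\{\ell\}$ is not admissible. It stays critical when $D$ is enlarged.

**Lemma 6.2 (Chain Lemma).** *Let $D\neq\emptyset$ be admissible. There are $O(|D|)$ disjoint chains whose links contain all but $O(|D|)$ of the critical lines.*

*Proof.* Let $\Gamma'=\hat\Gamma-D$. Call the outer vertices and the ends of the lines of $D$ *terminals*. A nonempty set without terminals has at least three boundary lines, and all of them lie in $\Gamma'$.

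We use the cactus of 2-cuts [9]. Two vertices belong to the same *node* if they are joined by three edge-disjoint paths in $\Gamma'$. Shrink the nodes to points and delete the loops. Since $\Gamma'$ has no bridge, every remaining line lies on exactly one cycle, and the 2-cuts of $\Gamma'$ are the pairs of lines on a common cycle.

*Step 1: lines between nodes.* The incidence graph of nodes and cycles is a forest. Its vertices of degree at most one are nodes containing terminals. Hence its vertices of degree at least three have total degree $O(|D|)$.

Call a node *plain* if it has no terminal and lies on exactly two cycles, both of length two. The other nodes have total degree $O(|D|)$. The plain nodes are pieces and form $O(|D|)$ chains. All but $O(|D|)$ of the lines between nodes belong to the links of these chains.

*Step 2: lines inside a node $X$.* Every cycle through $X$ determines a connected branch of $\Gamma'$, attached to $X$ by two lines. Replace the branch, including these two lines, by a *virtual edge*. This gives a 3-edge-connected graph $\hat X$ with vertex set $X$.

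Let $\ell$ be a critical line inside $X$. It lies in no 2-cut. So there is a partition into seven parts whose crossing lines are $\ell$ and a 7-cycle. The ends of $\ell$ divide this cycle into two arcs. Choose $\ell'$ in the longer arc and $\ell''$ in the shorter one. Then $\{\ell,\ell',\ell''\}$ is a cut of $\Gamma'$, and $\ell'$ lies on a cactus cycle of length at least four.

The induced cut of $\hat X$ has at least three edges. A virtual edge belongs to it only if its branch contains $\ell'$ or $\ell''$. So the cut has exactly three edges, and $\ell'$ alone separates the two ends of its branch. It follows that the cactus cycle of $\ell'$ passes through $X$. Thus $X$ is not plain, and $\ell$ lies in a 3-cut of $\hat X$ that contains a virtual edge.

*Step 3: the 3-cuts.* Two 3-cuts of a 3-edge-connected graph do not cross. Otherwise submodularity would force all four corners to have boundary three, and the union of two corners would have even boundary. The 3-cuts of $\hat X$ containing a virtual edge are therefore the edges of a tree. The vertices of this tree are disjoint, possibly empty, subsets of $X$.

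In the nodes that are not plain, mark the terminals and the ends of the virtual edges. There are $O(|D|)$ marks in total, and each leaf of such a tree contains one.

Let $Y$ be an unmarked tree vertex of degree two. It is nonempty, since its two cuts are distinct. A virtual edge in one of these cuts does not end in $Y$, so it lies in the other cut too. If the cuts share $k\ge1$ edges, then $Y$ has $6-2k$ boundary lines. This number is at least three, so $k=1$ and $Y$ is a piece. Two adjacent sets of this kind are joined by the two real lines of their common cut. These sets form $O(|D|)$ chains, and all but $O(|D|)$ of the cuts under consideration correspond to their links. $\square$

### 6.2 Simultaneous oscillation

List the lines of $\hat\Gamma$ other than $\ell_0$ in order of decreasing length. Start from $D_0$, go through the list, and add each line that keeps the set admissible. Let $S$ be the set of added lines, and let $S_j$ be those among the first $j$ of the list. Put

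$$\Theta=\max_\ell\langle\theta_\ell\rangle,\qquad\Pi=\prod_{\ell\in S}\langle\theta_\ell\rangle .$$

**Lemma 6.3.** *The average of $\prod_{\ell\notin D_0}f_\ell$ over the flows with given momenta on $D_0$ is bounded by $C^n\Pi^{-c_0r}$.*

*Proof.* Consider a partition of a component of $\hat\Gamma-D_0-S$ into $k\ge2$ parts, with $E$ crossing lines. We claim that

$$17E\ge18(k-1).\tag{6.1}$$

If the quotient graph is a cycle, then $E=k\le6$ and the claim holds. Otherwise suppress its vertices of degree two. This leaves $k'$ vertices and $E'\ge3k'/2$ edges. By admissibility, each edge replaces at most six lines. Thus $E-k=E'-k'\ge E'/3\ge E/18$, which proves (6.1).

By the theorem of Nash-Williams and Tutte [22], a multigraph has $m$ edge-disjoint spanning trees if every partition into $k$ parts has at least $m(k-1)$ crossing edges. Apply it with 17 copies of every line. We obtain spanning forests $T_1,\dots,T_{18}$ of $\hat\Gamma-D_0-S$ such that no line lies in all of them.

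For $h\in(\mathbb T^d)^S$, let $\pi_i(h)$ be the unique flow that equals $h$ on $S$ and vanishes outside $S\cup T_i$. Shift the integration variable by $\sum_i\pi_i(h_i)$ and average over $h_1,\dots,h_{18}$. The factors in $S$ then depend on $h_1+\dots+h_{18}$, while every other factor is independent of some $h_i$. Now use (3.1) and Lemma 3.1(d). $\square$

### 6.3 Time integration

**Lemma 6.4.** *There are an absolute constant $K$ and functions $M_\Gamma$ of the differences of the vertex times with the following properties. For small $\lambda$, for every choice of $D_0$, and whenever (C) holds,*

$$(\Theta\Pi)^{-K}\le M_\Gamma\prod_{\rm legs}\langle\theta_\ell\rangle^{-2}.\tag{6.2}$$

*The product is absent if $\nu=2$. Moreover, with one vertex time fixed and the others integrated over $\mathbb R$,*

$$\sum_{\Gamma:\ n\text{ vertices},\ g\text{ loops}}\int M_\Gamma\le C^n\,t_0^{(g-2)_+}\qquad(n\le t_0).\tag{6.3}$$

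*Proof.* Define

$$M_\Gamma=\sum_{\mathcal T,\mathcal F}\ \prod_{\ell\in \mathcal T\setminus \mathcal F}\langle\theta_\ell\rangle^{-2}\prod_{\ell\in \mathcal F}\langle\theta_\ell/t_0\rangle^{-2}.$$

The sum runs over spanning trees $\mathcal T$ of $\Gamma$ and subsets $\mathcal F\subset \mathcal T$ with $(\varsigma-2)_+$ elements. Then $\int M_\Gamma\le C^nt_0^{(\varsigma-2)_+}$. Lemma 6.1 gives (6.3); for $\varsigma\le2$ use $g!\le C^gt_0^{(g-2)_+}$.

To prove (6.2), construct $\mathcal T$ by going through the list from its end and keeping each line of $\Gamma$ that closes no cycle. The number of lines of $\mathcal T$ among the first $j$ then equals the number of new components created by removing these $j$ lines from $\Gamma$.

Each of the first $j$ lines lies in $D=D_0\cup S_j$ or is critical for $D$. The set $D$ is nonempty, because for $D_0=\emptyset$ the first line is always added. Apply Lemma 6.2, and remove the lines belonging to links first. Pieces are connected, so a link creates at most one new component, and it can do so only if both of its lines are removed. The other lines among the first $j$, which include the legs, number $O(1+|S_j|)$. Each of them creates at most one component.

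Let $\mathcal F$ consist of the first $(\varsigma-2)_+$ lines of $\mathcal T$. For every $j$, the first $j$ lines then include only $O(1+|S_j|)$ legs and lines of $\mathcal T\setminus \mathcal F$. Summation by parts gives

$$\prod_{\mathcal T\setminus \mathcal F}\langle\theta_\ell\rangle\prod_{\rm legs}\langle\theta_\ell\rangle\le(\Theta\Pi)^{O(1)}.\tag{6.4}$$

It remains to bound $\prod_{\mathcal F}\langle\theta_\ell/t_0\rangle$. Put $L=\lceil T/\varepsilon\rceil$, and let $j$ be the number of lines longer than $t_0$. We may assume $j\ge1$. Consider one of the chains obtained for this $j$. By (C), each of its pieces starts a path of increasing time that leaves the chain through its first or its last piece. Two such paths therefore cross all links of the chain, with at most one exception. Each path has at most $L$ lines longer than $t_0$. So at most $2L+1$ links of the chain have both lines longer than $t_0$.

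The count above now shows that only $O(L(1+|S_j|))$ lines of $\mathcal T$ are longer than $t_0$. Since $L$ is fixed and $t_0\to\infty$,

$$\prod_{\mathcal F}\langle\theta_\ell/t_0\rangle\le L^{O(L(1+|S_j|))}\le t_0^{1+|S_j|}\le\Theta\Pi .$$

Together with (6.4), this proves (6.2). $\square$

### 6.4 Bounds on the amplitudes

We now fix $r$ so large that $c_0r\ge20K$.

**Proposition 6.5.** *Assume (C). If $\nu\ge3$, then $|A|\le C^nM_\Gamma\prod_{\rm legs}\langle\theta_\ell\rangle^{-2}$. If $\nu=2$, then $\|A\|\le C^nM_\Gamma$.*

*Proof.* For $\nu\ge3$ the longest line belongs to $S$, so $\Theta\le\Pi$. The claim follows from Lemmas 6.3 and 6.4.

Let $\nu=2$. Powers of $n$ will be absorbed into $C^n$. We use the following observation. Suppose the ends of a line $\ell$ are joined by two edge-disjoint paths that avoid $\ell$ and the lines with fixed momentum. Shifting the flow along the two resulting cycles produces an integral

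$$\Big|\iint f_\ell(p_\ell+h_1+h_2)\,b_1(h_1)b_2(h_2)\,dh_1dh_2\Big|\le\|\check f_\ell\|_{\ell^\infty}\|b_1\|_\infty\|b_2\|_\infty .\tag{6.5}$$

The Fourier coefficients $\check f_\ell$ are bounded by Lemma 3.1(c).

The longest line lies on a cycle of $\Gamma$. Hence at least two lines satisfy $\langle\theta_\ell\rangle\ge\Theta/n$; we call such lines *long*.

*Step 1: the supremum norm.* We claim that $\|A_0\|_\infty\le C^n\Theta^{-r/10}$. Every 2-cut of $\Gamma$ separates the two outer vertices. The nodes of $\Gamma$ therefore form a sequence of connected sets, with two lines between consecutive ones. If a line inside a node has length at least $\Theta^{1/4}$, the claim follows from (6.5).

Otherwise, unless $\Theta=1$, the longest line $\ell$ and a second line $\ell'$ join two consecutive nodes. Their lengths differ by at most $2n\Theta^{1/4}$. Their species differ, because $\{\ell,\ell',\ell_0\}$ is a cut. Shift the flow along a cycle that passes through $\ell$ and $\ell'$ and otherwise stays in these two nodes. By (1.2), the integrand is $e^{i\Phi}m$ with $\Phi$ as in Lemma 3.1(c) and $\varrho_j\ge c\Theta$. By Lemma 3.1(a) and (b), $\|m\|\le C^n\Theta^{r/4}$. Part (c) now proves the claim.

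Take the geometric mean with Lemma 6.3 for $D_0=\{\ell_0\}$. By (6.2), we obtain $\|A_0\|_\infty\le C^nM_\Gamma$.

*Step 2: low frequencies.* On two long lines, split $m_\ell$ into $P_{\langle\theta_\ell\rangle^{3/5}}m_\ell$ and a remainder. Given $p$, the momentum of each line of $\Gamma$ is uniformly distributed. By the Schwarz inequality, the term with two remainders is at most $C^n\Theta^{-6r/5}$.

In each of the other terms, put a bounded test function on $\ell_0$. Then (6.5) applies in the 3-edge-connected graph $\hat\Gamma$ and bounds the $L^1$ norm by $C^n\Theta^{-d/30}$. The $L^2$ norm is thus at most $C^n\Theta^{-d/60}$. Altogether, $\|A_0\|_2\le C^n\Theta^{-6r/5}$. Combining this with Lemma 6.3, with weights $9/10$ and $1/10$, gives

$$\Theta^r\|A_0\|_2\le C^n\Theta^{-2r/25}\,\Pi^{-c_0r/10}\le C^nM_\Gamma .$$

This bounds $\xi^r\|A_{>\xi}\|_2$ for $\xi\le Cn\Theta$.

*Step 3: high frequencies.* Let $\xi\ge Cn\Theta$. Route the momentum $p$ along a path in $\Gamma$. On this path, replace the functions $f_\ell$ by $P_{\xi/n}f_\ell$ one at a time. The final expression has no frequency above $\xi$. Each of the at most $n$ differences has one line $\ell_1$ whose function has $L^2$ norm at most $C(\xi/n)^{-r}$, by Lemma 3.1(b). The other functions keep their bounds in $L^\infty$, in $U^{18}$ and on the Fourier coefficients, since $P_{\xi/n}$ is a convolution with a kernel of bounded $L^1$ norm.

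The momenta of $\ell_0$ and $\ell_1$ are independent, because $\hat\Gamma-\ell_0-\ell_1$ is connected. Such a difference is therefore an integral operator $\mathcal K$ applied to the function on $\ell_1$. Lemma 6.3 with $D_0\supset\{\ell_0,\ell_1\}$ bounds its kernel, so $\|\mathcal K\|_{1\to\infty}\le C^n\Pi^{-c_0r}$. Applying (6.5) to a long line other than $\ell_1$ gives $\|\mathcal K\|_{\infty\to1}\le C^n\Theta^{-3r/5}$. By interpolation and (6.2), $\|\mathcal K\|_{2\to2}\le C^nM_\Gamma$.

Hence $\xi^r\|(A_0)_{>\xi}\|_2\le C^nM_\Gamma$. Since $|u-v|\le n\Theta$, Lemma 3.1(b) transfers this bound to $A$. $\square$

## 7 The main term: Proof of Theorems 4.1 and 4.3

### 7.1 An approximate propagator

Consider two folds with couplings $z_1,z_2\in[0,1]$. Write $\tau=\lambda^2t$, $\tau'=\lambda^2s$ and $\tau_-=\min(\tau,\tau')$, and let $E_j(\tau,\tau')=\exp(-\int_{\tau'}^\tau\gamma^{(j)})$. We define a causal propagator by

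$$G_{\infty,jj}^{cq}=\mathbf 1_{t>s}E_j(\tau,\tau'),\qquad G_{\infty,jj}^{qc}=-\mathbf 1_{t<s}\overline{E_j(\tau',\tau)},\qquad G^{cc}_{\infty,jk}=E_j(\tau,\tau_-)F_{jk}(\tau_-)\overline{E_k(\tau',\tau_-)},$$

where $F_{jj}(\tau)=\frac12+\sigma W(z_j^2\tau)$, $F_{12}=F^>$ and $F_{21}=\sigma F^<$. By (2.3) and (3.2), $G_\infty$ is the sum of the series (5.1) when the self-energy is replaced by $\lambda^2\Sigma_\infty(\lambda^2u)\delta(u-v)$, where

$$\begin{gathered}\Sigma^{qc}_{\infty,jj}=-\gamma^{(j)},\qquad\Sigma^{cq}_{\infty,jj}=\overline{\gamma^{(j)}},\qquad\Sigma^{qq}_{\infty,jj}=-\tfrac12z_j^2\,(S^>+\sigma S^<)(W(z_j^2\tau)),\\ \Sigma^{qq}_{\infty,12}=-z_1z_2S^>(F),\qquad\Sigma^{qq}_{\infty,21}=-z_1z_2\,\sigma S^<(F).\end{gathered}\tag{7.1}$$

These are the values of the two-vertex skeleton when $G_\infty$ is frozen at its equal time limits and $u-v$ is integrated over $\mathbb R$. To check this, work in position space. Apart from the vertex factors, the skeleton for species $1,2,3$ is, respectively,

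$$G_2(u,v)G_3(v,u),\qquad G_1(u,v)G_3(u,v),\qquad -G_2(u,v)G_1(v,u).$$

The vertices contribute $-\lambda^2z_jz_k$, which gives the second line of (7.1). Within a fold, put $Q_\alpha=\frac12+\sigma_\alpha W_\alpha$. The $qc$ entries contain $Q_3-Q_2$, $Q_1+Q_3$ and $Q_2-Q_1$, which are the integrands of $\gamma_1,\gamma_2,\gamma_3$. The $cq$ entries contain their negatives, on the half-line $u<v$. The $qq$ entries contain $Q_2Q_3-\frac14$, $Q_1Q_3+\frac14$ and $\frac14-Q_1Q_2$, which are the integrands of $\frac12(S_\alpha^>+\sigma_\alpha S_\alpha^<)$.

### 7.2 The Dyson equation

Let $\|G\|_\tau$ be the supremum of $\|G(t,s)\|$ over all entries and all $t,s\le\lambda^{-2}\tau$. Put $B=1+\sup_{z\in[0,1]^2}\|G_\infty\|_T$, which is bounded by Lemma 3.2. We choose $\varepsilon$, depending on $B$, so small that the geometric series below converge.

From now on $\Sigma[G]$ contains only skeletons with at most $2N$ vertices. Let $G$ be causal with $\|G\|_T\le B$, and let $|z_j|\le2$. By Proposition 6.5 and (6.3),

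$$\|\Sigma[G](u,v)\|\le\lambda^2\kappa(u-v),\qquad\kappa=C\langle\cdot\rangle^{-2}+\kappa',\qquad\int\kappa'\le\lambda^{-2}\sum_{g\ge2}(C\lambda)^{2g}t_0^{g-2}\le C\lambda^2.\tag{7.2}$$

Here $\kappa'$ accounts for all skeletons with more than two vertices. By (C), no vertex is later than $\max(u,v)$. Since amplitudes are multilinear, we also have

$$\|\Sigma[G](u,v)-\Sigma[G'](u,v)\|\le\lambda^2\kappa(u-v)\,\|G-G'\|_{\lambda^2\max(u,v)}.\tag{7.3}$$

Let $\mathcal D(G)$ be the right side of (5.1). By (C), $\Sigma^{cc}=0$, while $\Sigma^{qc}$ and $\Sigma^{cq}$ stay in one fold and have their $q$-end later. In each term of (5.1) the times therefore first decrease and then increase. The turn occurs at a single factor $G_0^{cc}$ or $\Sigma^{qq}$. It follows that $\mathcal D(G)$ is causal and that the $k$-th term is bounded by $C^{k+1}/k!$.

We have $\mathcal D(G)-\mathcal D(G')=\mathcal D(G)(\Sigma[G]-\Sigma[G'])\mathcal D(G')$. By causality, only $u,v\le\max(t,s)$ contribute to the value of this expression at $(t,s)$. Thus (7.3) gives

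$$\|\mathcal D(G)-\mathcal D(G')\|_\tau\le C_1\int_0^\tau\|G-G'\|_{\tau'}\,d\tau' .\tag{7.4}$$

Now let $z\in[0,1]^2$. On each side of the diagonal, $G_\infty$ is Lipschitz in the kinetic times. By (7.1) and (7.2),

$$\Big\|\int\Sigma[G_\infty](u,v)G_\infty(v,s)\,dv-\lambda^2\Sigma_\infty(\lambda^2u)G_\infty(u,s)\Big\|=o(\lambda^2),$$

uniformly for $u$ at distance at least $\lambda^{-1}$ from $\{0,s,t_*\}$. For the remaining $u$ the left side is $O(\lambda^2)$. The same resolvent identity yields $\|\mathcal D(G_\infty)-G_\infty\|_T=o(1)$.

If we keep $G_\infty$ and move each coupling by at most $\eta$ in $\mathbb C$, this residual changes by at most $C\eta$. Choose $\eta$ so that it stays below $e^{-C_1T}$. By (7.4), the iterates $\mathcal D^k(G_\infty)$ then remain within distance one of $G_\infty$. They converge to a fixed point $G$, which is analytic in the couplings.

By (7.4), there is at most one fixed point of norm at most $B$. These local solutions therefore define a single analytic function on $\mathcal O^2$. For real couplings in $[0,1]$,

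$$\|G-G_\infty\|_T=o(1).\tag{7.5}$$

Equation (5.1) determines the Taylor coefficients at the origin recursively. Hence those of $G$ agree with those of the formal full propagator up to degree $2N$.

### 7.3 Correlation functions

Let $w'w$ have $m\le2N$ letters, at times $t_1,\dots,t_m$. The folds of $w'$ have coupling $z_1$, and those of $w$ have coupling $z_2$. For each pair of folds, use the solution of Section 7.2 with the corresponding couplings. Within one fold, use the solution with both couplings equal to that of the fold.

For a set $I$ of two letters, let $\mathcal C_I$ be the propagator between them. For $|I|\ge3$, let $\mathcal C_I$ be the sum of the skeletons with at most $2N$ vertices and legs $I$. Define

$$f_{w',w}=\sum\pm\prod_I\mathcal C_I ,$$

where the sum runs over the partitions of the letters without singletons, with the fermionic signs. By Section 5, this function has the required Taylor coefficients.

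To bound it, give the $i$-th letter the weight $\beta_i=m_j^{-1/2}$, where $t_i\in[j,j+1)$. Then

$$|f_{w',w}|\prod_i\beta_i\le\exp\Big(\sum_I|\mathcal C_I|\prod_{i\in I}\beta_i\Big).\tag{7.6}$$

The function $\mathcal J(s)=\sum_i\beta_i\langle s-t_i\rangle^{-2}$ satisfies $\mathcal J\le C\sqrt m$ and $\int\mathcal J^2\le Cm$. By Lemma 3.1(c), $|\mathcal C_{\{i,k\}}|\le C\langle t_i-t_k\rangle^{-2}$. So the pairs contribute at most $Cm$ to the exponent.

For $|I|=\nu\ge3$ we use Proposition 6.5. By (C), the sum over types and folds costs only $C^n$. Summing over the letter attached to a leg gives the factor $\mathcal J$, evaluated at the time of the adjacent vertex. We bound $\nu-2$ of these factors by their supremum. For the last two we use $2\mathcal J(s)\mathcal J(s')\le\mathcal J(s)^2+\mathcal J(s')^2$. Recall that $n=\nu-2+2g$ and $m\le t_0$. By (6.3), the contribution to the exponent is at most

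$$Cm\sum_{\nu\ge3,\ g\ge0}(C\lambda)^{\nu-2+2g}\,m^{(\nu-2)/2}\,t_0^{g}\le Cm\sum_{\nu,g}(C\sqrt\varepsilon)^{\nu-2+2g}\le Cm .$$

Since $\prod_i\beta_i^{-1}\le C^m\sqrt{(w'w)!}$, (7.6) proves Theorem 4.1.

For fixed $m$, the left side of the last display is $O(\lambda)$. So only the pairings survive in the limit. For $w'=a_\alpha^*(y,s)$ and $w=a_\alpha(x,t)$,

$$f_{w',w}=\sigma_\alpha\int e^{ip\cdot(x-y)-i(t-s)\omega_\alpha(p)}\,G^{cc}_{21}(t,s;p)\,dp .$$

At $z_1=z_2=1$ we have $F^<=W$. Now (7.5) proves Theorem 4.3. $\square$

## 8 Error terms: Proof of Theorem 4.2

Put

$$\delta_\Lambda(\phi(x,t),w)=\phi_\Lambda(x,t)\Psi(w)-\Psi(\phi(x,t)w),\qquad\Delta(t,w)=\sup_{\phi,x}\,\limsup_\Lambda\|\delta_\Lambda(\phi(x,t),w)\|.$$

The vector $\Psi(w)$ has at most $|w|+N$ particles. By (2.1), the interacting Bose field differs from the free one by an operator of norm at most $C\lambda\langle t\rangle^{1+d/2}$. Together with (4.1), this gives the a priori bound

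$$\|\delta_\Lambda(\phi(x,t),w)\|\le\lambda^{-C}C^{|w|}\sqrt{w!}\qquad(|w|<N),\tag{8.1}$$

uniformly in $\Lambda$ and $x$.

The formal series satisfy (2.1) with coupling $\lambda h(\zeta)$. Writing $h=\sum_i h_i\zeta^i$, we obtain

$$\Psi(\phi(x,t)w)=\phi^0(x,t)\Psi(w)+\lambda\int_0^tds\sum_yg_\phi(x-y,t-s)\sum_{n\le N}\Big(\sum_{i\le N-n}h_i\Big)\psi_n(\phi'\phi''w),$$

where $\phi'$ and $\phi''$ are taken at $(y,s)$. Since $h(1)=1$, the inner sum is $1+O(R^{n-N})$. By (4.1), the sum over $n$ differs from $\Psi(\phi'\phi''w)$ by at most $NR^{-N}C^{|w|+1}\sqrt{w!}$.

We subtract this identity from (2.1) applied to $\Psi(w)$, and use

$$\phi'_\Lambda\phi''_\Lambda\Psi(w)-\Psi(\phi'\phi''w)=\phi'_\Lambda\,\delta_\Lambda(\phi'',w)+\delta_\Lambda(\phi',\phi''w).$$

The only interacting field that multiplies an error is $\phi'_\Lambda$, and it has norm one. The terms with $y\notin\Lambda$ vanish as $\Lambda\uparrow\mathbb Z^d$. By (8.1) we may take the upper limit under the sum and the integral. For $|w|\le N-2$ this gives

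$$\Delta(t,w)\le C\lambda\int_0^t\langle t-s\rangle^{d/2}\Big[\Delta(s,w)+\sup_{\phi,y}\Delta\big(s,\phi(y,s)w\big)+NR^{-N}C^{|w|}\sqrt{w!}\Big]ds .\tag{8.2}$$

Iterate (8.2) $\lfloor N/2\rfloor$ times and use (8.1) at the end. After $k$ steps there are times $t=s_0>s_1>\dots>s_k$, and each step has added at most one letter. Let $k_j$ be the number of $s_1,\dots,s_k$ in $[j,j+1)$. The initial word has fixed length, so the current word $\tilde w$ satisfies $\tilde w!\le C^k\prod_jk_j!$.

The ordered times with given $(k_j)$ have volume at most $\prod_j1/k_j!$, which cancels these factorials. Let $n_i=\lfloor s_{i-1}\rfloor-\lfloor s_i\rfloor$. For any $0<\mu<1$, the $k$-fold integral is at most

$$(C\lambda)^k\sum_{n_1+\dots+n_k\le t_*}\ \prod_i(1+n_i)^{d/2}\le e^{\mu t_*}\big(C\lambda\mu^{-1-d/2}\big)^k .$$

Choose $\mu=\lambda^{1/(d+2)}$, so that the last bracket equals $C\sqrt\lambda$. Then

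$$\Delta(t,w)\le\lambda^{-C}e^{\mu t_*}\Big[R^{-N}+(C\sqrt\lambda)^{\lfloor N/2\rfloor}\Big].$$

Since $\mu t_*=o(\lambda^{-2})$ and $N\ge c\lambda^{-2}$, Theorem 4.2 follows. $\square$

## Appendix A Estimates on propagators

### A.1 Proof of Lemma 3.1

(a) The product $\prod_iP_{\xi/n}m_i$ has no frequency above $\xi$. Replace the factors by the $m_i$ one at a time.

(b) For $\xi\ge C\langle\theta\rangle$, the Fourier coefficients of $e^{i\theta\omega}$ with $|x|>\xi/2$ have $\ell^1$ norm at most $Ce^{-c\xi}$, by analyticity. Split $m$ at frequency $\xi/2$.

(c) By van der Corput's lemma in each coordinate, the Fourier coefficients of $e^{i\Phi}$ are at most $C\langle\theta\rangle^{-d/3}$. The coefficients of $P_\xi m$ have $\ell^1$ norm at most $C\xi^{d/2}\|m\|_2$. With $\xi=\langle\theta\rangle^{3/5}$ this gives the first bound. The remainder $m-P_\xi m$ contributes at most $C\xi^{-r}\|m\|$. The argument only requires $d\ge18r$.

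(d) The 18-fold difference of $\theta\cos p$ is $\theta\prod_i(2\sin\frac{h_i}2)\cos(p+c(h))$. Integrate first over $p$, and use that $|\sin|^{-1/2}$ is integrable. This gives $\|e^{i\theta\cos}\|_{U^{18}}^{2^{18}}\le C\langle\theta\rangle^{-1/2}$. Expanding $P_\xi m$ into characters, we obtain

$$\|e^{i\theta\omega}P_\xi m\|_{U^{18}}\le C\xi^{d/2}\langle\theta\rangle^{-2^{-19}d}\|m\| .$$

For the remainder use $\|f\|_{U^{18}}^{2^{18}}\le\|f\|_1\|f\|_\infty^{2^{18}-1}$. The choice $\xi=\langle\theta\rangle^{2^{-19}}$ proves the claim. $\square$

### A.2 Proof of Lemma 3.2

Fix $p_\alpha=p$, and let $q$ be the integration variable. By (1.2), after a translation of $q$ that depends smoothly on $p$,

$$\Omega=\sum_j\varrho_j(p)\cos q^{(j)}+\Omega_0(p),$$

with smooth coefficients and $\varrho_j\ge c$. So $|\nabla_q\Omega|$ is comparable to the distance of $q$ from $\{0,\pi\}^d$. The dyadic shell at distance $b$ from this set contributes at most $Cb^{d-2-2k}$ to $\int\delta(\Omega)|\nabla_q\Omega|^{-2k}dq$, uniformly in $\Omega_0$. This integral is therefore bounded for $k\le d/4$.

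We have

$$\partial_p\delta(\Omega)=(\partial_p\Omega)\,|\nabla_q\Omega|^{-2}\,\nabla_q\Omega\cdot\nabla_q\delta(\Omega).$$

Mollify $\delta$ and integrate by parts after each derivative in $p$. After $k$ derivatives, the coefficients are $O(|\nabla_q\Omega|^{-2k})$, and the two functions in $S$ carry at most $k$ derivatives in total. Interpolation between $C^0$ and $C^k$ gives

$$\|S(F)\|_{C^k}\le C\|F\|_\infty\|F\|_{C^k}\qquad(0\le k\le d/4).\tag{A.1}$$

The corresponding bilinear bound holds as well.

Thus (2.2) is locally well posed in these spaces. The Duhamel form of (2.3) preserves $W^\lessgtr\ge0$. Hence $0\le W_1,W_2\le1$ and $\partial_\tau W_3\le C(1+W_3)$, so the solution is global. By (A.1) and Gronwall's inequality, it stays bounded in $C^{4r}$ on $[0,T]$.

Taking $r$ derivatives of the integrand of $\gamma$ costs a factor $\langle s\rangle^r$ and leaves an amplitude in $C^{3r}$. Lemma 3.1(c), with $3r$ in place of $r$, gains $\langle s\rangle^{-9r/5}$. So $W\mapsto\gamma$ is a bounded affine map from $C^{4r}$ to $C^r$.

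Finally, write (3.2) in Duhamel form. The modulus of its damping factor is the geometric mean of the damping factors in the equations (2.3) for $W(z_1^2\tau)$ and $W(z_2^2\tau)$. By the Schwarz inequality, the Picard iteration preserves the bound

$$|F^\lessgtr(\tau)|^2\le W^\lessgtr(z_1^2\tau)\,W^\lessgtr(z_2^2\tau).$$

It therefore converges on $[0,T]$, and (A.1) gives the bounds in $C^r$. For $z_1=z_2=1$, equation (3.2) is solved by $W^\lessgtr$, so $F^\lessgtr=W^\lessgtr$ by uniqueness. $\square$
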